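\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rank}}

\title{Induced projections and long linear strands\\ of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

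\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a globally generated line bundle with $r+1$ sections on a normal complex projective variety $X$. We show that, once $r$ is large in terms of $j$ alone, the Koszul group $K_{r-j,1}(X,L)$ is nonzero if and only if the image of $X$ in $\PP^r$ lies on a rational normal scroll of dimension $j$. In large codimension this extends Green's $K_{p,1}$ theorem from the last two positions of the linear strand to any fixed number of positions.

The proof has a parallel in the idea of reading graded Betti numbers as averages over induced subcomplexes. Generic points of $X$ take the place of the vertices, and coordinate projections take the place of the induced subcomplexes.

As an application, Green's conjecture on canonical curves holds for every smooth curve whose genus is large compared with its Clifford index.
\end{abstract}

\section{Introduction}

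This article is about the length of the linear strand of a projective variety. Let $X$ be a normal complex projective variety and $L$ a globally generated line bundle on it. Put $V=H^0(X,L)$ and $r=\dim V-1$. The \emph{linear strand} consists of the Koszul groups
\[
K_{p,1}(X,L)=\frac{\ker\bigl(\Lambda^pV\otimes V\to\Lambda^{p-1}V\otimes H^0(X,L^2)\bigr)}{\Lambda^{p+1}V},\qquad p\ge1 .
\]
In words, $K_{1,1}$ is the space of quadrics containing the image of $X$ in $\PP^r$, the group $K_{2,1}$ is the space of linear relations among these quadrics, and so on.

If the image of $X$ lies on a rational normal scroll of dimension $j<r$, then $K_{r-j,1}(X,L)\neq0$. The problem of finding a converse, that is, of describing the varieties whose linear strand reaches position $r-j$, goes back to Green~\cite{Gre84}. We solve it for every $j$ and all $r$ that are large compared with $j$.

\subsubsection*{Previous work}
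For arbitrary varieties, the answer has been known in the last two possible positions.

\begin{theorem}[Green's $K_{p,1}$ theorem {\cite[Theorem 3.c.1]{Gre84}}]
\label{thm:kp1}
Let $X'\subset\PP^r$ be the image of $X$ and let $m=\dim X'$. Then $K_{r-j,1}=0$ for $j<m$. If $K_{r-m,1}\ne0$, then $X'$ has minimal degree. If $K_{r-m-1,1}\neq0$, then $\deg X'\le r-m+2$ or $X'$ lies on an $(m+1)$-fold of minimal degree.
\end{theorem}

Refinements are due to Nagel and Pitteloud~\cite{NP94}, Ehbauer~\cite{Ehb94}, and Han and Kwak~\cite{HK15}. Eisenbud conjectured that, if the quadrics of $X$ are spanned by quadrics of rank at most four, then the length of the linear strand is explained by the $2\times2$ minors of a $1$-generic matrix. Schenck and Stillman~\cite{SS12} showed that this is false without further hypotheses.

Two cases concerning curves have received most of the attention. The first is that of line bundles whose degree is large compared with the genus. Here $K_{r-j,1}\ne0$ exactly when the gonality is at most $j$, by a theorem of Ein and Lazarsfeld~\cite{EL15} which Rathmann~\cite{Rat16} made effective. The second is that of the canonical bundle, where $K_{p,2}(C,K_C)$ is dual to $K_{g-2-p,1}(C,K_C)$.

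\begin{conjecture}[Green~\cite{Gre84}]
\label{conj:green}
Let $C$ be a smooth projective curve of genus $g$ and let $0\le p\le g-3$. Then $K_{p,2}(C,K_C)=0$ if and only if $\Cliff(C)>p$.
\end{conjecture}

The ``only if'' part was proved by Green and Lazarsfeld \cite[Appendix]{Gre84}. The ``if'' part is known for all curves when $p=0$ (Noether), $p=1$ (Petri) and $p=2$ (Voisin~\cite{Voi88}, Schreyer~\cite{Sch91}). For larger $p$, the results we know of put conditions on the curve. Schreyer~\cite{Sch89} treated general $k$-gonal curves of large genus, Voisin~\cite{Voi02,Voi05} general curves, and Aprodu and Farkas~\cite{AF11} curves on K3 surfaces. Aprodu~\cite{Apr05} proved the conjecture for $k$-gonal curves with $\dim W^1_{k+n}\le n$ for $0\le n\le g-2k+2$. His criterion covers a large class of curves. It excludes those with infinitely many pencils of minimal degree, which exist with fixed gonality and arbitrarily large genus; some general covers of this kind are handled in~\cite{AF12}. See \cite{Far26} for a recent survey.

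\medskip

Our method has a parallel in simplicial complexes. Codenotti, Santos and Spreer~\cite{CSS20}, building on Bagchi and Datta~\cite{BD14}, study graded Betti numbers as averages over all induced subcomplexes. They point out that the underlying distribution on subsets of the ground set is exchangeable, and they control the linear strand by adding one vertex at a time. The extremal spheres are the stacked ones, in which every new vertex is attached in the same way. All three features have counterparts below.

\subsubsection*{Outline of the paper}
The main result is the following.

\begin{theorem}[proved in Section~\ref{ssec:main}]
\label{thm:main}
For every $j\ge1$ there is a number $r_0(j)$ with the following property. Let $L$ be a globally generated line bundle on a normal complex projective variety $X$, let $V=H^0(X,L)$, and assume that $r=\dim V-1\ge r_0(j)$. Then the following are equivalent.
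\begin{enumerate}[\rm(a)]
\item $K_{r-j,1}(X,L)\neq0$.
\item There are a nonconstant rational function $f$ on $X$ and a subspace $U\subset V$ of codimension $j$ with $fU\subset V$.
\item The image of $X$ in $\PP^r$ lies on a rational normal scroll of dimension $j$.
\end{enumerate}
\end{theorem}

The bound $r_0(j)$ does not depend on the dimension, the degree or the genus of $X$. This uniformity is what makes the theorem applicable to canonical curves.

\begin{corollary}[proved in Section~\ref{ssec:canonical}]
\label{cor:green}
For every $p\ge0$ there is a number $g_0(p)$ such that every smooth complex projective curve $C$ of genus at least $g_0(p)$ satisfies
\[
K_{p,2}(C,K_C)=0\quad\Longleftrightarrow\quad\Cliff(C)>p .
\]
In particular, for each $c$, Conjecture~\ref{conj:green} holds for all curves of Clifford index $c$ outside finitely many genera.
\end{corollary}

We do not prove Conjecture~\ref{conj:green} in the remaining genera, and we give no explicit value for $r_0(j)$ or $g_0(p)$. Some lower bound on $r$ is needed in Theorem~\ref{thm:main}, see Example~\ref{ex:veronese}.

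In Section~\ref{sec:setup} we take $r+1$ generic points of $X$ as a ground set and attach to each subset $W$ an \emph{induced projection} $X[W]$. An inequality in the spirit of Hochster's formula shows that, under (a), every $X[W]$ with $|W|=j+2$ lies on a quadric. This step is a form of the projection of syzygies used in \cite{Ehb94,Apr02}, and of the comparison between linear strand and quadratic persistence in~\cite{BSSV22}.

Section~\ref{sec:fibration} contains the main new argument. We enclose $X[W]$ in a variety of bounded degree and smallest possible dimension, and show that each point added to $W$ raises the degree of this variety by exactly one. After boundedly many steps it is therefore swept out by a one-parameter family of linear spaces. Comparing all subsets $W$ shows that the syzygies in (a) come from a scroll over a curve of bounded genus (Theorem~\ref{thm:fibration}).

In Section~\ref{sec:scrolls} we produce a pencil from a syzygy of such a scroll (Theorem~\ref{thm:scroll}). Here we combine the symmetric product method of Voisin~\cite{Voi02} and Ein and Lazarsfeld~\cite{EL15} with Green's linear syzygy theorem~\cite{Gre99}. Section~\ref{sec:applications} finishes the proof and gives applications to canonical curves and toric varieties.

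\section{Setup and first properties of induced projections}
\label{sec:setup}

\subsection{Notation and conventions}

We work over $\C$, and varieties are reduced and irreducible. Throughout, $V$ is a vector space of dimension $r+1$, the space $\PP^r$ consists of the lines in $V^*$, and $1\le j<r$. For $X\subset\PP^r$ we write $I_2(X)$ for the space of quadrics containing $X$.

\subsubsection*{Degrees}
We use B\'ezout's inequality \cite[Example 8.4.2]{Ful98}: every irreducible component of $Y\cap Y'$ has degree at most $\deg Y\cdot\deg Y'$. We also use three standard facts about a variety $Y\subsetneq\PP^m$ of dimension $n\ge1$ and degree $d$.
\begin{enumerate}[(D1)]
\item A birational image of $Y$ under a map given by quadrics has degree at most $2^nd$.
\item If the projection from a smooth point of $Y$ is birational onto its image, then the image has degree $d-1$.
\item $\Sing Y$ lies on a hypersurface of degree at most $d$ that does not contain $Y$.
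\end{enumerate}
For (D3), project $Y$ finitely and birationally onto a hypersurface in $\PP^{n+1}$ and take a nonzero partial derivative of its equation.

\subsubsection*{Linear syzygies}
For a nondegenerate variety $X\subset\PP^r$, define $K_{p,1}(X)$ as in the introduction, with $\Sym^2V/I_2(X)$ in place of $H^0(X,L^2)$. Then $K_{p,1}(X,L)$ is the group $K_{p,1}$ of the image of $X$.

Identify $\Lambda^{r-j}V$ with $\Lambda^{j+1}V^*$, so that contractions become wedge products. An element of $\Lambda^{r-j}V\otimes V$ is then a linear map $\omega\colon V^*\to\Lambda^{j+1}V^*$, and its Koszul differential is the quadratic map
\[
\eta_\omega\colon V^*\to\Lambda^{j+2}V^*,\qquad \eta_\omega(v)=v\wedge\omega(v).
\]
We call $\omega$ a \emph{syzygy of level $j$} of $X$ if $\eta_\omega$ vanishes on the cone over $X$. We call it \emph{trivial} if $\omega(v)=v\wedge s$ for some $s\in\Lambda^jV^*$. Thus $K_{r-j,1}(X)$ is the space of syzygies of level $j$ modulo the trivial ones.

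\begin{lemma}
\label{lem:koszul}
For every subspace $F\subseteq V^*$ and every $i\ge0$, the sequence
\[
\Lambda^iV^*\longrightarrow\Lambda^{i+1}V^*\otimes F^*\longrightarrow\Lambda^{i+2}V^*\otimes\Sym^2F^*
\]
given by wedging with $v\in F$ is exact. The kernel of the first map consists of the multiples of $\det F$. In particular, $\omega$ is trivial if and only if $\eta_\omega=0$.
\end{lemma}

\begin{proof}
The complex $\Lambda V^*\otimes\Sym F^*$ is the tensor product of $\Lambda(V^*/F)$ with the Koszul complex $\Lambda F\otimes\Sym F^*$. The only cohomology of the latter is $\det F\otimes\Sym^0F^*$. For the last claim take $F=V^*$.
\end{proof}

In Section~\ref{sec:scrolls} we need the following result.

\begin{theorem}[Green~\cite{Gre99}; see {\cite[Theorem 7.1]{Eis05}}]
\label{thm:linsyz}
Let $M=\bigoplus_{q\ge0}M_q$ be a finitely generated graded module over $\Sym V_0$, for a finite-dimensional space $V_0$. Let $\mathcal R\subseteq V_0\otimes M_0$ be the affine cone of all tensors $v\otimes\rho$ with $v\rho=0$. If the Koszul map $\Lambda^pV_0\otimes M_0\to\Lambda^{p-1}V_0\otimes M_1$ is not injective, then
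\[
p\le\max\{\dim M_0-1,\ \dim\mathcal R\}.
\]
\end{theorem}

\subsection{Ground sets and induced projections}

Let $X\subset\PP^r$ be a nondegenerate variety, and fix a countable algebraically closed subfield $k_0\subset\C$ over which it is defined.

\begin{definition}
A \emph{ground set} for $X$ is a set $\Gamma$ of $r+1$ points of $X$ which, as a point of $X^{r+1}$, lies on no proper subvariety defined over $k_0$. For $W\subseteq\Gamma$, let $\PP[W]\cong\PP^{|W|-1}$ be the target of the projection from the span of $\Gamma\setminus W$. The \emph{induced projection} $X[W]\subseteq\PP[W]$ is the closure of the image of $X$.
\end{definition}

Ground sets exist because $\C$ is uncountable. We fix one. Since $X$ is nondegenerate, the points $y\in\Gamma$ are represented by a basis $(x_y)$ of $V^*$. Let $(t_y)$ be the dual basis. Then $X[W]$ is a nondegenerate variety in the coordinates $t_y$ with $y\in W$.

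\begin{remark}
For the union of coordinate subspaces associated with a simplicial complex, the same coordinate projection gives the arrangement of the subcomplex induced on $W$. This explains the name.
\end{remark}

The field automorphisms of $\C$ that fix $k_0$ and every point of $\Gamma\setminus W$ act on $\PP[W]$ and preserve $X[W]$. They preserve dimensions and degrees, and they take singular loci to singular loci. We call a closed subset of $\PP[W]$ \emph{intrinsic} if it is invariant under all of them.

\begin{lemma}[Exchangeability]
\label{lem:exchange}
\leavevmode
\begin{enumerate}[\rm(i)]
\item The number $\dim I_2(X[W])$ depends only on $|W|$. The same holds for the existence of a variety of given dimension and degree containing $X[W]$.
\item If $Z\subset\PP[W]$ is intrinsic and does not contain $X[W]$, then $Z$ contains no point of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
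Any two ordered ground sets are generic points of $X^{r+1}$ over $k_0$, so they are conjugate under an automorphism of $\C$ fixing $k_0$. Applying this to two orderings of $\Gamma$ gives (i).

For (ii), let $y\in W$. The points $y'$ that can replace $y$ in the ground set form the complement of countably many proper subvarieties of $X$, so they are dense. Each of them is conjugate to $y$ by an automorphism fixing $k_0$ and the points of $\Gamma\setminus\{y\}$. If $Z$ contained $y$, it would contain the images of all $y'$, and hence $X[W]$.
\end{proof}

The next statement is our substitute for Hochster's formula.

\begin{proposition}
\label{prop:hochster}
Let $\omega$ be a syzygy of level $j$ of $X$, and write $\eta_\omega=\sum_{|W|=j+2}q_W\,x_W$ with $x_W=\bigwedge_{y\in W}x_y$. Then $q_W\in I_2(X[W])$ for every $W$. Consequently,
\[
\dim K_{r-j,1}(X)\le\sum_{|W|=j+2}\dim I_2(X[W]).
\]
If $K_{r-j,1}(X)\neq0$, then every $X[W]$ with $|W|\ge j+2$ lies on a quadric.
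\end{proposition}

\begin{proof}
For $y\in\Gamma$ we have $x_y\wedge\omega(x_y)=0$, so $\omega(x_y)$ is a multiple of $x_y$. Let $J\subset\Lambda V^*$ be the ideal generated by the $x_y$ with $y\notin W$. If $z$ lies in the span of these vectors, then $z$ and $\omega(z)$ both lie in $J$. Hence
\[
q_W(v+z)\,x_W\equiv\eta_\omega(v+z)\equiv\eta_\omega(v)\equiv q_W(v)\,x_W\pmod J .
\]
So $q_W$ involves only the coordinates $t_y$ with $y\in W$. It vanishes on $X$, and therefore on $X[W]$.

By Lemma~\ref{lem:koszul}, the map $\omega\mapsto(q_W)_W$ is injective on $K_{r-j,1}(X)$. This gives the inequality. By Lemma~\ref{lem:exchange}(i) all terms of the sum equal their average, so all are positive if one is. For larger $W$, take the cone over a quadric belonging to a subset of size $j+2$.
\end{proof}

Quadrics allow us to undo a projection.

\begin{lemma}[Adding a point]
\label{lem:add}
Let $W'=W\cup\{y\}$ with $y\notin W$, and assume that $X[W']$ lies on a quadric. Let $Y\subsetneq\PP[W]$ be an $n$-dimensional variety containing $X[W]$. Then there is a variety $Y'\subset\PP[W']$ containing $X[W']$, of degree at most $2^n\deg Y$, which projects birationally from $y$ onto $Y$.
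\end{lemma}

\begin{proof}
The common singular locus of the quadrics in $I_2(X[W'])$ is an intrinsic proper linear subspace. By Lemma~\ref{lem:exchange}(ii), some $q\in I_2(X[W'])$ is smooth at $y$. Since $q(y)=0$, we can write $q=\ell\,t_y+q'$, where $\ell\neq0$ and $q'$ are forms in the coordinates of $\PP[W]$. The form $\ell$ does not vanish on $X[W]$. The map $u\mapsto(\ell(u)u,-q'(u))$ is a section of the projection over $\{\ell\ne0\}$, and it takes a dense subset of $X[W]$ to a dense subset of $X[W']$. Let $Y'$ be the closure of the image of $Y$, and apply (D1).
\end{proof}

\section{Long linear strands and fibrations over curves}
\label{sec:fibration}

The aim of this section is to show that syzygies of a fixed level come from a one-parameter family of linear spaces. No normality assumption is needed for this.

\subsection{Varieties of small degree}

The next lemma is of a classical type, see \cite{Har69,Hor83}. We include a proof that allows arbitrary singularities.

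\begin{lemma}
\label{lem:small}
Let $Y\subset\PP^{m-1}$ be a nondegenerate variety of dimension $n\ge1$ and degree $d=m-n+\delta$, where $m-n>3\delta+5$. Then there are a smooth projective curve $B$ of genus at most $\delta$ and a dominant morphism $\psi\colon Y\setminus\Sing Y\to B$, each fiber of which lies in an $(n-1)$-plane contained in $Y$. For general $y\in Y$, the closure of the fiber through $y$ is the only $(n-1)$-plane of $Y$ through $y$.
\end{lemma}

\begin{proof}
A general curve section of $Y$ is nondegenerate of degree $d<2(m-n)$ in $\PP^{m-n}$. By Clifford's theorem, the hyperplane bundle on its normalization is nonspecial. By Riemann--Roch, its geometric genus $\gamma$ is at most $\delta$. This settles the case $n=1$, and in general it gives $d>4\gamma+5$.

Let $n=2$. Let $S\to Y$ be the minimal resolution and $H$ the pullback of the hyperplane class. Since $K_S\cdot H=2\gamma-2-d<0$, the surface $S$ has negative Kodaira dimension, and so $K_S^2\le9$. Hence
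\[
(K_S+H)^2=K_S^2+4\gamma-4-d<0,
\]
and $K_S+H$ is not nef. As $H$ is nef, the cone theorem provides a $K_S$-negative extremal ray on which $K_S+H$ is negative. This ray is not spanned by a $(-1)$-curve, since such a curve would have $H$-degree zero, contrary to minimality. If $S=\PP^2$, then $d\le4$, which is also impossible. So $S$ is a $\PP^1$-bundle whose fibers $f$ satisfy $H\cdot f=1$, and a line passes through a general point of $Y$.

Suppose that a second line passes through this point, and let $\ell$ be its strict transform. Then $\ell^2\ge0$, because $S$ has at most one negative curve. Thus $(\ell+f)^2\ge2$, and the Hodge index theorem gives $2d\le(H\cdot(\ell+f))^2=4$, a contradiction. So the line is unique.

Now let $n\ge2$ be arbitrary and let $y\in Y$ be general. The directions of the lines of $Y$ through $y$ form a closed subset of $\PP(T_yY)=\PP^{n-1}$. By the case of a general surface section through $y$, this subset meets a general line in exactly one point. It is therefore the union of one hyperplane and a set of codimension at least two. Hence exactly one $(n-1)$-plane of $Y$ passes through $y$.

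These planes form an irreducible curve in the Grassmannian. Let $B$ be its smooth projective model. A general curve section of $Y$ meets a general plane of the family in one point, so $B$ has genus $\gamma$. The tautological $\PP^{n-1}$-bundle over $B$ maps birationally onto $Y$. By Zariski's main theorem, its fiber over a smooth point $y$ is connected, so it is either a point or a copy of $B$. In the second case all the planes pass through $y$ and lie in the embedded tangent space at $y$, which would make $Y$ linear. So the map is an isomorphism over the smooth locus, and $\psi$ is the bundle projection.
\end{proof}

\subsection{Adding one point at a time}

Put $c(j)=\bigl(25(j+2)4^j\bigr)^{2^j}$.

\begin{theorem}
\label{thm:fibration}
Let $X\subset\PP^r$ be a nondegenerate variety with $r\ge c(j)$ and $K_{r-j,1}(X)\ne0$. Then there is a dominant rational map $\phi\colon X\dashrightarrow B$ to a smooth projective curve of genus at most $c(j)$ with the following property. For general $b\in B$, the subspace $F_b\subset V^*$ spanned by the fiber over $b$ has dimension at most $j$, and $\eta_\omega$ vanishes on $F_b$ for every syzygy $\omega$ of level $j$.
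\end{theorem}

\begin{proof}
\emph{Step 1: choosing the dimension.} Define $\Delta_j=j+2$ and $\Delta_{n-1}=25\cdot4^j\Delta_n^2$ for $n=j,\dots,1$. Then $\Delta_j<\dots<\Delta_0\le c(j)$. Say that $X$ is \emph{$n$-bounded} if, for some $W$ with $j+2\le|W|\le\Delta_n$, the variety $X[W]$ lies on a variety of dimension at most $n$ and degree at most $\Delta_n$.

By Proposition~\ref{prop:hochster}, $X$ is $j$-bounded. It is not $0$-bounded, since $X[W]$ is nondegenerate. Let $n\in\{1,\dots,j\}$ be smallest such that $X$ is $n$-bounded, and put $\Delta=\Delta_n$. By Lemma~\ref{lem:exchange}(i) there is an $m$ with $j+2\le m\le\Delta$ such that every $X[W]$ with $|W|=m$ lies on a variety of dimension at most $n$ and degree at most $\Delta$. By minimality, its dimension is exactly $n$.

Let $e=5\cdot2^j\Delta$, so that $e^2=\Delta_{n-1}$. Suppose that $m\le|W|\le4\Delta+1$ and that $Y\supseteq X[W]$ is a variety of dimension $n$ and degree at most $e$. We claim that:
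\begin{enumerate}[(1)]
\item $Y$ is the only such variety;
\item $X[W]\not\subseteq\Sing Y$;
\item every quadric containing $X[W]$ contains $Y$.
\end{enumerate}
If one of these fails, then $X[W]$ lies in a component of $Y\cap Z$, where $Z\not\supseteq Y$ has degree at most $e$; for (2) this uses (D3). That component has dimension less than $n$ and degree at most $\Delta_{n-1}$. Since $|W|\le\Delta_{n-1}$, this contradicts the choice of $n$.

By (1), the set $\Sing Y$ is intrinsic. So (2) and Lemma~\ref{lem:exchange}(ii) give a fourth property:
\begin{enumerate}
\item[(4)] every point of $W$ is a smooth point of $Y$.
\end{enumerate}

\emph{Step 2: counting degrees.} We show by induction on $|W|$ that for $m\le|W|\le4\Delta+1$ such a variety $Y=Y_W$ exists, and that
\begin{equation}
\label{eq:degree}
\deg Y_W\le\Delta+|W|-m\le5\Delta .
\end{equation}
This holds for $|W|=m$. Let $W'=W\cup\{y\}$. Lemma~\ref{lem:add} lifts $Y_W$ to a variety containing $X[W']$ of degree at most $2^n\cdot5\Delta\le e$, which is then $Y_{W'}$. The projection $\pi\colon Y_{W'}\dashrightarrow Y_W$ is birational, and by (4) its center is a smooth point. So $\deg Y_{W'}=\deg Y_W+1$ by (D2).

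\emph{Step 3: the fibration.} Let $|W|\in\{4\Delta,4\Delta+1\}$ and write $\deg Y_W=|W|-n+\delta$. By \eqref{eq:degree} we have $\delta\le\Delta-m+n\le\Delta-2$, and therefore $|W|-n\ge3\Delta+2>3\delta+5$. Lemma~\ref{lem:small} gives a map $\psi_W$ from the smooth locus of $Y_W$ to a curve $B_W$ of genus at most $\Delta$. By (2), it induces a rational map $\phi_W\colon X\dashrightarrow B_W$. This map is dominant, because $X[W]$ does not lie in an $(n-1)$-plane.

Let $|W|=4\Delta$ and $W'=W\cup\{y\}$. The birational linear projection $\pi$ maps a general plane of the family on $Y_{W'}$ onto an $(n-1)$-plane through a general point of $Y_W$. By the uniqueness in Lemma~\ref{lem:small}, the maps $\psi_{W'}$ and $\psi_W\circ\pi$ have the same general fibers. So they agree up to an isomorphism $B_{W'}\cong B_W$. Both are defined at a general point of $X[W']$, hence $\phi_{W'}$ and $\phi_W$ agree up to the same isomorphism.

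Any two subsets of size $4\Delta$ are connected by alternately adding and removing a point. So all the $\phi_W$ are a single map $\phi\colon X\dashrightarrow B$, up to isomorphisms of the target.

\emph{Step 4: returning to $\PP^r$.} Let $b\in B$ be general. For every $W$ of size $4\Delta$, the projection of $F_b$ to the coordinates in $W$ has dimension at most $n$ and lies in the cone over $Y_W$. If $\dim F_b>n$, then some $n+1$ coordinates are independent on $F_b$, and a set $W$ containing them gives a contradiction. So $\dim F_b\le n\le j$.

Let $q_{W_0}$ be a coefficient of $\eta_\omega$, and choose $W\supset W_0$ of size $4\Delta$. By Proposition~\ref{prop:hochster}, $q_{W_0}$ lies in $I_2(X[W])$. By (3) it vanishes on $Y_W$, and therefore on $F_b$.
\end{proof}

\begin{remark}
Step 2 is the counterpart of stacking. In a stacked ball, each new vertex adds one facet, and so raises the degree of the Stanley--Reisner ring by one. Lemma~\ref{lem:add} alone would only give exponential growth.
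\end{remark}

\section{Syzygies of scrolls over curves of bounded genus}
\label{sec:scrolls}

We now study the families of linear spaces that Theorem~\ref{thm:fibration} provides. In this section $B$ is a smooth projective curve, $\OO=\OO_B$, and $K_B$ is its canonical bundle.

\subsection{Syzygies as cohomology classes}

Let $E$ be a globally generated vector bundle on $B$ and let $V=H^0(E)$. Then $E^*$ is a subbundle of $V^*\otimes\OO$. We denote the quotient by $Q_E$. For $i\ge0$ put
\[
G^i(E)=\ker\bigl(\Lambda^iV^*\otimes\OO\to\Lambda^{i+1}V^*\otimes E\bigr),\qquad P^i(E)=(\Lambda^iV^*\otimes\OO)/G^i(E).
\]
By Lemma~\ref{lem:koszul}, $G^i(E)\cong\det E^*\otimes\Lambda^{i-\rk E}Q_E$ is the subbundle of multiples of $\det E^*$. It follows that
\begin{equation}
\label{eq:sum}
G^j(E\oplus E')=\bigoplus_{i=0}^jG^i(E)\otimes G^{j-i}(E').
\end{equation}
For a line bundle $L$ we have $G^i(L)=L^{-1}\otimes\Lambda^{i-1}Q_L$ and $P^i(L)=\Lambda^iQ_L$. We allow $E=0$, in which case $G^0(E)=\OO$.

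\begin{lemma}
\label{lem:section}
Let $j<\dim V$, and let $\omega\colon V^*\to\Lambda^{j+1}V^*$ be a nontrivial linear map such that $\eta_\omega$ vanishes on every fiber $E_b^*$. Then $h^0(P^j(E))>\dim\Lambda^jV^*$.
\end{lemma}

\begin{proof}
The fibers $E_b^*$ span $V^*$. A global section of $G^j(E)$ is thus an element of $\Lambda^jV^*$ annihilated by wedging with all of $V^*$, so it is zero. Hence $\Lambda^jV^*\to H^0(P^j(E))$ is injective.

Restricting $\omega$ to the fibers gives a section of $\Lambda^{j+1}V^*\otimes E$. By Lemma~\ref{lem:koszul} it lies in the subbundle $P^j(E)$. If it came from some $s\in\Lambda^jV^*$, then $\omega(v)=v\wedge s$ would hold on all fibers, and hence on $V^*$.
\end{proof}

We call a subbundle $G$ of a trivial bundle $T\otimes\OO$ \emph{$H^1$-injective} if the map $H^1(G)\to T\otimes H^1(\OO)$ is injective. The conclusion of Lemma~\ref{lem:section} implies that $G^j(E)$ is not $H^1$-injective.

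\subsection{One positive summand}

For $E_0=0$, the following lemma is the argument of~\cite{EL15}.

\begin{lemma}
\label{lem:one}
For all $j,\gamma,t$ there is a number $\lambda$ with the following property. Let $B$ have genus at most $\gamma$. Let $E_0$ be a globally generated bundle of rank at most $j$ and degree at most $t$, and let $L$ be a line bundle of degree at least $\lambda$. Let $0\le i\le j$ and $1\le a\le j$. If $G^i(E_0)\otimes G^a(L)$ is not $H^1$-injective, then there is an effective divisor $A$ with
\[
h^0(A)\ge2,\qquad \deg A\le a,\qquad \deg A+h^0(E_0)-h^0(E_0(-A))\le a+i .
\]
\end{lemma}

\begin{proof}
Write $V_0=H^0(E_0)$, $\mathcal F=G^i(E_0)^*\otimes K_B$ and $T=\Lambda^iV_0\otimes H^0(K_B)$. By Serre duality, the hypothesis says that the natural map
\begin{equation}
\label{eq:dual}
T\otimes\Lambda^aH^0(L)\longrightarrow H^0\bigl(\mathcal F\otimes G^a(L)^*\bigr)
\end{equation}
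is not surjective.

\emph{Step 1: localizing at a divisor.} Let $B_a$ be the $a$-th symmetric product, $\sigma\colon B\times B_{a-1}\to B_a$ the addition map, and $\mathrm{pr}$ the projection to $B$. The bundle $\mathcal F^{[a]}=\sigma_*\mathrm{pr}^*\mathcal F$ has fiber $H^0(\mathcal F|_D)$ at $D\in B_a$. Put $N_L=\det L^{[a]}$. We use the following standard facts, see \cite[Section 1]{EL15}. First,
\[
H^0(N_L)=\Lambda^aH^0(L),\qquad \mathrm{pr}_*\sigma^*N_L=L\otimes\Lambda^{a-1}Q_L^*=G^a(L)^* .
\]
Second, for $o\in B$ we have $N_{L(o)}=N_L(o+B_{a-1})$, and the divisor $o+B_{a-1}$ is ample. By the projection formula, \eqref{eq:dual} is obtained from the evaluation map
\[
\mathrm{ev}\colon T\otimes\OO_{B_a}\longrightarrow\mathcal F^{[a]}
\]
by tensoring with $N_L$ and taking global sections.

We claim that $\lambda$ can be chosen so that $H^1(\ker(\mathrm{ev})\otimes N_L)=0$ whenever $\mathrm{ev}$ is surjective and $\deg L\ge\lambda$. Write $L=L_0(d\cdot o)$ with $\deg L_0=0$. Each $E_0$ is a quotient of $\OO^{j+1}$ of bounded degree. Hence all tuples $(B,o,L_0,E_0)$ occur in one family over a base of finite type. Stratify the base so that $h^0(E_0)$ is constant on each stratum. On a stratum, the locus where $\mathrm{ev}$ is surjective is open. Over this locus the sheaves $\ker(\mathrm{ev})\otimes N_{L_0}$ form a vector bundle on the relative symmetric product, and $o+B_{a-1}$ is relatively ample. Relative Serre vanishing and base change prove the claim, for each of the finitely many pairs $(i,a)$.

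Since \eqref{eq:dual} is not surjective, neither is $\mathrm{ev}$. So there is an effective divisor $D$ of degree $a$ such that $T\to H^0(\mathcal F|_D)$ is not surjective.

\emph{Step 2: finding the pencil.} Dualizing by residues, we get a nonzero element
\[
\xi\in H^0\bigl(G^i(E_0)(D)|_D\bigr)\subseteq\Lambda^iV_0^*\otimes H^0(\OO_D(D))
\]
that maps to zero in $\Lambda^iV_0^*\otimes H^1(\OO)$. Thus $\xi\in\Lambda^iV_0^*\otimes M_0$, where $M_0=H^0(\OO(D))/\C$. Let $M_1=H^0(E_0(D)|_D)$. Multiplication of sections makes $M_0\oplus M_1$ a graded $\Sym V_0$-module. By the definition of $G^i(E_0)$, the element $\xi$ maps to zero in $\Lambda^{i+1}V_0^*\otimes M_1$. So Theorem~\ref{thm:linsyz} applies with $p=h^0(E_0)-i$.

A nonzero $\rho\in M_0$ is represented by a nonconstant function, with some polar divisor $D'\le D$. We have $v\rho=0$ exactly when $v\in H^0(E_0(-D'))$. For a given $D'$, the nonzero tensors $v\otimes\rho$ of this kind form a set of dimension at most $h^0(D')-2+h^0(E_0(-D'))$. There are finitely many $D'$, and the expression for $D'=D$ is at least $\dim M_0-1$. Hence there is a divisor $0\le D'\le D$ with $s:=h^0(D')-2\ge0$ and
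\[
h^0(E_0)-i\le s+h^0(E_0(-D')).
\]
Let $A$ be obtained from $D'$ by removing $s$ of its points, counted with multiplicity. Then $h^0(A)\ge2$ and $\deg A\le a-s$. Moreover, $h^0(E_0)-h^0(E_0(-A))\le i+s$, because $A\le D'$.
\end{proof}

\subsection{Arbitrary bundles}

\begin{theorem}
\label{thm:scroll}
For all $j$ and $\gamma$ there is a number $N(j,\gamma)$ with the following property. Let $B$ have genus at most $\gamma$, and let $E$ be a globally generated bundle of rank at most $j$ with $h^0(E)\ge N(j,\gamma)$. If there is a map $\omega$ as in Lemma~\ref{lem:section}, then there is an effective divisor $A$ on $B$ with
\[
h^0(A)\ge2\qquad\text{and}\qquad h^0(E(-A))\ge h^0(E)-j .
\]
\end{theorem}

\begin{proof}
Let $\lambda(t)$ be the number from Lemma~\ref{lem:one}, enlarged so that $\lambda(t)>2\gamma+2j$. Define
\[
t_0=0,\qquad t_{m+1}=\max\{t_m,\ j(\gamma+\lambda(t_m))\},\qquad N(j,\gamma)=t_j+j+1 .
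\]

\emph{Step 1: a filtration.} A globally generated bundle satisfies $h^0\le\deg+\rk$, so $\deg E>t_j$. By Riemann--Roch, a bundle of slope $\mu$ has a line subbundle of degree at least $\mu-\gamma$. Start with $E$. As long as the current quotient, of rank $m$ say, has degree greater than $t_m$, divide it by such a line subbundle.

The process stops after $k\ge1$ steps, at a globally generated quotient $E_0$ of some rank $m\ge0$ and degree at most $t_m$. The line bundles $L_1,\dots,L_k$ that were removed satisfy
\[
\deg L_l\ge t_{m+1}/j-\gamma\ge\lambda(t_m).
\]

\emph{Step 2: splitting the filtration.} The filtration defines a family of bundles over the affine line with general member $E$ and special member $\bar E=E_0\oplus L_1\oplus\dots\oplus L_k$. All members are globally generated. Since $H^1(L_l)=0$, they all have the same $h^0$. So the bundles $P^j$ also form a family. By Lemma~\ref{lem:section} and semicontinuity, $h^0(P^j(\bar E))>\dim\Lambda^jH^0(\bar E)^*$, and $G^j(\bar E)$ is not $H^1$-injective.

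By \eqref{eq:sum}, there are numbers with $j_0+\dots+j_k=j$ such that $G_0\otimes\dots\otimes G_k$ is not $H^1$-injective, where $G_0=G^{j_0}(E_0)$ and $G_l=G^{j_l}(L_l)$. This bundle is nonzero, so $j_l\ge1$ for $l\ge1$. Renumber the $L_l$ so that $a=j_1$ is the smallest of $j_1,\dots,j_k$. Then $j_0+ka\le j$.

\emph{Step 3: removing $L_2,\dots,L_k$.} For $l\ge2$, consider the inclusion
\[
G_0\otimes\dots\otimes G_l\ \subset\ G_0\otimes\dots\otimes G_{l-1}\otimes\Lambda^{j_l}H^0(L_l)^* .
\]
Its cokernel is $G_0\otimes\dots\otimes G_{l-1}\otimes\Lambda^{j_l}Q_{L_l}$. Each $G_i$ lies in a trivial bundle, so the cokernel embeds in a direct sum of copies of
\[
G_1\otimes\Lambda^{j_l}Q_{L_l}=L_1^{-1}\otimes\Lambda^{a-1}Q_{L_1}\otimes\Lambda^{j_l}Q_{L_l}.
\]
If $\deg L>2g(B)$, then $Q_L$ is semistable \cite[Theorem 1.2]{But94} of slope $\deg L/(\deg L-g(B))\le2$. In characteristic zero, tensor products and exterior powers of semistable bundles are semistable. So the displayed bundle is semistable of slope at most $2j-\deg L_1<0$, and it has no sections. The inclusion is therefore injective on $H^1$. Composing these inclusions for $l=k,\dots,2$ shows that $G_0\otimes G_1$ is not $H^1$-injective.

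\emph{Step 4: counting conditions.} Let $A$ be the divisor given by Lemma~\ref{lem:one} with $i=j_0$. Since $\deg A\le j$, we have $H^1(L_l(-A))=0$ for all $l$. Hence
\[
h^0(E)-h^0(E(-A))=k\deg A+h^0(E_0)-h^0(E_0(-A))\le(k-1)a+a+j_0\le j .\qedhere
\]
\end{proof}

\section{Linear strands of canonical curves and toric varieties}
\label{sec:applications}

We first combine the two previous sections, and then translate condition (b) of Theorem~\ref{thm:main} for two classes of varieties.

\subsection{Proof of the main theorem}
\label{ssec:main}

Let $r_0(j)=\max\{c(j),N(j,c(j))\}$.

(b)$\Rightarrow$(c). Let $u_1,\dots,u_{r-j+1}$ be a basis of $U$. The matrix of linear forms with rows $(u_i)$ and $(fu_i)$ has rank at most one on $X$. It is $1$-generic, because $(\alpha+\beta f)u\ne0$ for $(\alpha,\beta)\neq0$ and $u\neq0$. So its $2\times2$ minors define a rational normal scroll, possibly a cone, of dimension $j$; see \cite[Chapter 6]{Eis05}.

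(c)$\Rightarrow$(a). The Eagon--Northcott complex shows that the scroll has a nontrivial syzygy of level $j$. This is also a syzygy of every nondegenerate subvariety of the scroll.

(a)$\Rightarrow$(b). Let $\omega$ be a nontrivial syzygy of level $j$, and apply Theorem~\ref{thm:fibration} to the image of $X$. Choose a resolution $\widetilde X\to X$ on which the resulting map $\phi$ to $B$ is a morphism, and keep the notation $L$ for the pullback. Since $X$ is normal, $H^0(B,\phi_*L)=V$.

Let $E$ be the image of $V\otimes\OO_B\to\phi_*L$. It is torsion free, so it is a globally generated vector bundle. From $V\subseteq H^0(E)\subseteq H^0(\phi_*L)$ we get $H^0(E)=V$. For general $b$, the fiber $E_b^*$ is the span $F_b$. Thus $\rk E\le j$, and by continuity $\eta_\omega$ vanishes on all fibers of $E^*$.

Let $A$ be the divisor given by Theorem~\ref{thm:scroll}. Choose a nonconstant function $f\in H^0(\OO(A))$ and a subspace $U\subseteq H^0(E(-A))$ of codimension $j$ in $V$. Then $fU\subseteq H^0(E)=V$, so $f\circ\phi$ satisfies (b). \qed

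\subsection{Canonical curves}
\label{ssec:canonical}

Recall that for $g\ge4$ the Clifford index $\Cliff(C)$ is the minimum of
\[
\Cliff(A)=g+1-h^0(A)-h^0(K_C-A)
\]
over all divisors $A$ with $h^0(A)\ge2$ and $h^0(K_C-A)\ge2$.

\begin{proof}[Proof of Corollary~\ref{cor:green}]
Put $j=p+1$ and $g_0(p)=r_0(j)+1$. By Green's duality theorem \cite[Theorem 2.c.6]{Gre84}, the group $K_{p,2}(C,K_C)$ is dual to $K_{r-j,1}(C,K_C)$, where $r=g-1$.

Suppose that these groups are nonzero. Take $f$ and $U$ from Theorem~\ref{thm:main}, and let $A$ be the polar divisor of $f$. Then $h^0(A)\ge2$ and $U\subseteq H^0(K_C-A)$. So $h^0(K_C-A)\ge g-j\ge2$, and $\Cliff(C)\le\Cliff(A)\le j-1=p$. The converse is the nonvanishing theorem of Green and Lazarsfeld \cite[Appendix]{Gre84}.

That theorem holds in every genus. So a curve of Clifford index $c$ satisfies all of Conjecture~\ref{conj:green} as soon as $g\ge g_0(p)$ for every $p<c$.
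\end{proof}

\begin{remark}
This proof does not use Voisin's theorem on general curves, nor any dimension estimate for Brill--Noether loci.
\end{remark}

\subsection{Toric varieties}

Let $P\subset\mathbb R^n$ be an $n$-dimensional lattice polytope with $r+1$ lattice points, and let $(X_P,L_P)$ be the associated polarized toric variety. Here $V$ is spanned by the monomials $z^a$ with $a\in P\cap\Z^n$.

\begin{corollary}
\label{cor:toric}
If $r\ge r_0(j)$, then $K_{r-j,1}(X_P,L_P)\ne0$ if and only if the lattice points of $P$ can be covered by $j$ parallel lines.
\end{corollary}

\begin{proof}
We show that, for any $r>j$, the covering condition is equivalent to (b). Suppose that the lattice points lie on $j$ lines, with primitive direction $w$. By convexity, the points on each line are consecutive. So we can take $f=z^w$, with $U$ inside the span of the monomials that are not last on their line.

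Conversely, let $f$ and $U$ satisfy (b). Let $\nu$ be the valuation on $\C(X_P)$ that sends a Laurent polynomial to its lexicographically smallest exponent. After subtracting a constant from $f$, we may assume that $w=\nu(f)\neq0$. The valuation takes $r+1-j$ different values $a$ on $U\setminus\{0\}$, and each of them satisfies $a,a+w\in P\cap\Z^n$. On every line in direction $w$, the last lattice point of $P$ is not among these values. So at most $j$ such lines contain lattice points of $P$.
\end{proof}

For polygons, Castryck, Cools, Demeyer and Lemmens~\cite{CCDL19} conjectured that the length of the linear strand is governed by the lattice width. Corollary~\ref{cor:toric} is a statement of this kind in all dimensions, for polytopes with many lattice points. We close with the example announced in the introduction.

\begin{example}
\label{ex:veronese}
Let $X=\PP^2$ and $L=\OO(j)$ with $j\ge2$, so that $r=\binom{j+2}2-1$. The nonvanishing theorem of Green and Lazarsfeld, applied to $L=\OO(1)\otimes\OO(j-1)$, gives $K_{p,1}\neq0$ for $p=\binom{j+1}2=r-j$. On the other hand, each edge of the corresponding triangle has $j+1$ lattice points, so the lattice points cannot be covered by $j$ parallel lines. By the proof of Corollary~\ref{cor:toric}, condition (b) fails. Hence any admissible bound in Theorem~\ref{thm:main} satisfies $r_0(j)\ge\binom{j+2}2$.
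\end{example}

\end{document}
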